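\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CcI}{C_c^\infty}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\Lap}{\Delta}
\newcommand{\Lb}{\underline{L}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ang}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title[Resonances of convex obstacles]{A logarithmic resonance-free region for arbitrary convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Dirichlet scattering by a compact convex set in two or three dimensions, with no assumption on its boundary. We prove that the cut-off resolvent continues to a logarithmic region below the real axis and satisfies the non-trapping estimate there. The region and the constants depend only on the diameter of the obstacle. The example of a segment in the plane shows that the logarithm cannot be improved.

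The proof establishes the very weak Huygens principle of Baskin and Wunsch in this setting. In place of a propagation theorem at the boundary we use a nonfocusing inequality centered at each point of the obstacle.

As an application, we obtain a resonance wave expansion outside every convex obstacle in three dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\RR^n$, with $n=2$ or $3$, be an obstacle such that
\begin{enumerate}
\item $K$ is compact and convex,
\item $0\in K$ and $\diam K\le1$.
\end{enumerate}
The second condition is only a normalization. We assume no smoothness and no curvature bound, and $K$ may have empty interior. Polyhedra, solid cones and cylinders, flat convex screens, and bodies with a dense set of corners are all allowed.

Write $\Lap$ for the nonnegative Laplacian, $P$ for its Dirichlet realization on $\Omega=\RR^n\setminus K$, and $R(\lambda)=(P-\lambda^2)^{-1}$ for $\Im\lambda>0$. We prove the following.

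\begin{theorem}\label{thm:res}
Let $0<\kappa<1/4$ and $\chi\in\CcI(\RR^n)$. There are constants $\lambda_0,C,T$, independent of $K$, such that $\chi R(\lambda)\chi$ continues holomorphically to
\[
\Re\lambda>\lambda_0,\qquad \Im\lambda>-\kappa\log\Re\lambda,
\]
and satisfies there
\[
\norm{\chi R(\lambda)\chi}_{L^2\to L^2}\le C|\lambda|^{-1}e^{T|\Im\lambda|}.
\]
\end{theorem}

For an obstacle of diameter $D$, rescaling gives the region $\Im\lambda>-(\kappa/D)\log(D\Re\lambda)$. Recall that $\chi R(\lambda)\chi$ always continues meromorphically, to $\mathbb C$ if $n=3$ and to the logarithmic cover if $n=2$ \cite[Chapter 4]{DZ}. Its poles are the resonances. In three dimensions Theorem~\ref{thm:res} yields an expansion of scattered waves to every exponential order.

\begin{corollary}\label{cor:exp}
Let $n=3$ and $A>0$. Only finitely many resonances $\lambda_j$ satisfy $\Im\lambda_j\ge-A$. If none lies on $\Im\lambda=-A$, then for large $t$
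\[
\chi\frac{\sin t\sqrt P}{\sqrt P}\chi
=-i\sum_{\Im\lambda_j>-A}\operatorname*{Res}_{\lambda=\lambda_j}\big(e^{-i\lambda t}\chi R(\lambda)\chi\big)+E_A(t),
\]
where $\norm{E_A(t)}_{L^2\to H^1}\le Ce^{-At}$.
\end{corollary}

Two methods have been used to find resonance-free regions for convex obstacles. The multiplier method of Morawetz \cite{M} gives exponential decay outside star-shaped obstacles in odd dimensions \cite{LMP} and a resonance-free strip, whose optimal width was found by Ralston \cite{R}. This method needs essentially no regularity (see Chandler-Wilde and Monk \cite{CWM}), but it gave no more than a strip.

Larger regions come from the \emph{generalized Huygens principle}, which says that the wave kernel is eventually smooth on compact sets. This was proved for smooth convex bodies by Morawetz and Ludwig \cite{ML}, and holds for all smooth non-trapping obstacles by the theorem of Melrose and Sj\"ostrand \cite{MS}. It implies a logarithmic region by the work of Lax and Phillips \cite{LP} and Vainberg \cite{V}. For smooth boundaries of positive curvature there is even a cubic region \cite{HL,SZ}. The constants in these results depend on derivatives of the boundary.

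The closest result to ours is that of Baskin and Wunsch \cite{BW}. They obtained a logarithmic region for non-trapping conic manifolds, and for non-trapping polygons in the plane with no three vertices collinear. Galkowski \cite{G} and Hillairet and Wunsch \cite{HW} then studied its width and the resonances at its edge. These arguments treat finitely many isolated singular points. Propagation theorems for edges and corners are available \cite{Va,MVW}, but the diffractive improvement of \cite{MVW} assumes regularity along glancing rays, and every ray joining two boundary points of a convex obstacle is glancing. (See also \cite[\S1.1]{CSGS} on the scarcity of propagation results for non-smooth obstacles.) To our knowledge, it was not known whether the resonances of a general convex obstacle leave every strip, even for a cube in $\RR^3$.

The cubic region of the smooth case does not survive in this generality.

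\begin{proposition}\label{prop:segment}
A segment of length one in $\RR^2$ has resonances
\[
\lambda_k=2\pi k-\tfrac{3i}{2}\log k+O(1),\qquad k\to+\infty .
\]
\end{proposition}

Thus in the plane the shape of the region in Theorem~\ref{thm:res} is optimal, and the best constant $\kappa$ lies between $1/4$ and $3/2$. We do not determine this constant, and we do not prove an analogue of Proposition~\ref{prop:segment} in $\RR^3$.

We deduce Theorem~\ref{thm:res} from a very weak Huygens principle in the sense of \cite{BW}. It says that the cut-off wave group gains almost a quarter of a derivative per unit time. Let $U(t)=e^{-it\sqrt P}$.

\begin{theorem}\label{thm:huygens}
Let $0<\kappa<1/4$ and $\chi\in\CcI(\RR^n)$. There is $T_0$ such that, for all $\psi\in\CcI((0,\infty))$ and $T_1>T_0$,
\[
\norm{\chi U(t)\psi(h\sqrt P)\chi}_{L^2\to L^2}\le Ch^{\kappa(|t|-T_0)},
\qquad T_0\le|t|\le T_1,\quad 0<h\le1 .
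\]
Both $T_0$ and $C$ are independent of $K$.
\end{theorem}

The strategy is that of \cite{BW}. A wave emitted by a cone point has bounded angular momentum about that point. It therefore cannot focus on the next cone point, and by the results of Melrose and Wunsch \cite{MW} it is smoother after the second diffraction. This finite gain can be iterated, and it suffices for Vainberg's argument.

Here \emph{every} point of $K$ plays the part of a cone point. Since $K$ is star-shaped about each of its points, a multiplier identity propagates one order of angular regularity about each of them, however rough the boundary is. By duality, a wave in $\RR^3$ that has been near $K$ for longer than $\diam K$ has time-integrated mass $O(\ep^3)$ in any ball of radius $\ep$ centered on $K$. The boundary is covered by $O(\ep^{-2})$ such balls, so the mass within distance $\ep$ of $K$ is $O(\ep)$. Farther from $K$, with $\ep$ slightly larger than $h^{1/2}$, each wave packet escapes freely in one of the two time directions. This count gives nothing when $n\ge4$, and the multiplier has no sign for the Neumann condition. We leave those cases open.

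\section{Geometric set-up}

Throughout, functions on $\Omega$ are extended by zero, and times range over a bounded interval. Constants, including those implicit in $O(h^\infty)$, are independent of $K$ and $h$. We may assume that $h$ is small and that all cut-off functions are real.

\subsection{Convex obstacles}\label{sec:convex}

Let $d(x)=\dist(x,K)$ and $K_b=\{d\le b\}$, so that $\diam K_b\le1+2b$. We use two further consequences of convexity.
\begin{itemize}
\item[(a)] The function $d$ is convex. Hence for every $x$ and every unit vector $\omega$, at least one of the functions $s\mapsto d(x\pm s\omega)$ is nondecreasing on $[0,\infty)$.
\item[(b)] The nearest-point map onto $K$ is $1$-Lipschitz and takes the sphere $|x|=2$ onto $\pa K$. Hence $\pa K$ has an $\ep$-net with at most $C\ep^{1-n}$ points.
\end{itemize}

\subsection{The wave group}

The operator $\cos t\sqrt P$ propagates supports with speed at most one. It agrees with $\cos t|D|$ on functions supported in $\{d>|t|\}$, where $|D|=\sqrt\Lap$ on $\RR^n$. For $\psi\in\CcI((0,\infty))$, Fourier inversion gives
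\begin{equation}\label{eq:cos}
U(t)\psi(h\sqrt P)=\int m_h(s)\cos\big((t-s)\sqrt P\big)\,ds,
\end{equation}
where $m_h(s)=\pi^{-1}\int e^{-is\sigma}\psi(h\sigma)\,d\sigma$. Here
\[
\norm{m_h}_{L^1}\le C,\qquad \int_{|s|\ge\rho}|m_h|\le C_N(h/\rho)^N .
\]
Thus $U(t)\psi(h\sqrt P)$ enlarges supports by at most $|t|+\rho$, up to an error $O((h/\rho)^N)$. Also
\begin{equation}\label{eq:local}
\norm{\psi(h\sqrt P)f-\psi(h|D|)f}\le C_N(h/\rho)^N\norm f
\quad\text{if }\supp f\subset\{d\ge\rho\}.
\end{equation}
Complex conjugation exchanges $U(t)$ and $U(-t)$.

\subsection{Nonfocusing}

The following inequality is our only information about the interaction of waves with the boundary. It is proved in Appendix~\ref{sec:multiplier}.

\begin{proposition}\label{prop:nonfocus}
Let $K$ be any compact convex subset of $\RR^3$, let $x_0\in K$, and put $r=|x-x_0|$. If $f\in L^2(\Omega)$ is supported in $\{r<T\}$, then
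\[
\int_T^\infty\!\!\int_\Omega r^{-3}\,\big|\cos(t\sqrt P)f\big|^2\,dx\,dt\le\int_\Omega(T-r)^{-2}|f|^2\,dx .
\]
\end{proposition}

Summing over the centers $x_0$ shows that, at late times, little mass lies in a thin layer around $K$.

\begin{lemma}\label{lem:layer}
Let $n=2$ or $3$. Fix $b>0$, $T_1>1+4b$ and $\psi\in\CcI((0,\infty))$. If $\supp f\subset K_b$ and $h\le\ep\le1$, then
\[
\int_{1+4b}^{T_1}\norm{U(\pm t)\psi(h\sqrt P)f}_{L^2(K_\ep)}^2\,dt\le C\ep\norm f^2 .
\]
\end{lemma}

\begin{proof}
Suppose first that $n=3$. For $x_0\in K$ we have $r\le1+b$ on $\supp f$. Proposition~\ref{prop:nonfocus} with $T=1+3b$ gives
\[
\int_{1+3b}^\infty\norm{\cos(t\sqrt P)f}_{L^2(B(x_0,2\ep))}^2\,dt\le C\ep^3\norm f^2 .
\]
By \S\ref{sec:convex}(b), $\Omega\cap K_\ep$ is covered by $C\ep^{-2}$ of these balls. Hence
\begin{equation}\label{eq:coslayer}
\int_{1+3b}^\infty\norm{\cos(t\sqrt P)f}_{L^2(K_\ep)}^2\,dt\le C\ep\norm f^2 .
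\end{equation}
Now use \eqref{eq:cos} and Minkowski's inequality. The range $|s|\le b$ is controlled by \eqref{eq:coslayer}, and the rest contributes $O(h^\infty)\norm f$.

For $n=2$ we add a variable. Let $I=[-b/2,b/2]$, choose $\theta\in\CcI(I)$ of norm one, and let $P'=P+D_{x_3}^2$ on $\Omega\times\RR$. For bounded times, $\cos(t\sqrt{P'})(f\otimes\theta)$ is also the solution outside the compact convex set $K\times[-M,M]$, provided $M$ is large. For $x_0\in\pa K\times I$ we have $r\le1+2b$ on $\supp(f\otimes\theta)$. Also, $(\Omega\cap K_\ep)\times I$ is covered by $C\ep^{-2}$ balls $B(x_0,2\ep)$ with such centers. The preceding argument therefore gives
\[
\int_{1+4b}^{T_1}\norm{e^{\mp it\sqrt{P'}}\psi(h\sqrt{P'})(f\otimes\theta)}_{L^2(K_\ep\times I)}^2\,dt\le C\ep\norm f^2 .
\]
For $\sigma\ge0$ and $\xi\in\RR$, replacing $\sigma$ by $\sqrt{\sigma^2+\xi^2}$ changes $e^{\mp it\sigma}\psi(h\sigma)$ by at most $Ch(1+\xi^2)$. Thus the function in the last norm differs from $(U(\pm t)\psi(h\sqrt P)f)\otimes\theta$ by $O(h)\norm f$ in $L^2$. Since $h^2\le\ep$, the lemma follows.
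\end{proof}

\section{Decomposition of the wave propagator}

Fix $0<\delta<1/2$ and put
\[
\ep=h^{1/2-\delta}.
\]
Choose $g\in\CcI(B(0,1))$ of norm one, and define wave packets
\[
\varphi_{x,\xi}(y)=h^{-n/4}e^{i(y-x)\cdot\xi/h}\,g\big((y-x)/\sqrt h\big).
\]
With $d\mu=(2\pi h)^{-n}dx\,d\xi$, Plancherel's theorem gives
\begin{gather}
\ang{v,w}=\int\ang{v,\varphi_{x,\xi}}\ang{\varphi_{x,\xi},w}\,d\mu,\label{eq:frame}\\
\int_{x\in Y}|\ang{v,\varphi_{x,\xi}}|^2\,d\mu\le\norm v_{L^2(Y+B(0,\sqrt h))}^2 .\label{eq:frame2}
\end{gather}
A packet whose ray keeps a distance $\ep/2$ from $K$ is not affected by the obstacle.

\begin{lemma}\label{lem:packet}
Let $J\subset(0,\infty)$ be a compact interval containing $\supp\psi$ in its interior. Let $\varphi=\varphi_{x,\xi}$ with $d(x)\ge\ep/2$. The following hold uniformly in $(x,\xi)$.
\begin{enumerate}
\item If $|\xi|\notin J$, then $\norm{\psi(h\sqrt P)\varphi}=O(h^\infty)$.
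\item Suppose $|\xi|\in J$, and let $\omega=\xi/|\xi|$. If $d(x+s\omega)\ge\ep/2$ for all $s$ between $0$ and $t$, then $U(t)\psi(h\sqrt P)\varphi$ is $O(h^\infty)$ in $L^2$ outside any ball of fixed radius about $x+t\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:local} with $\rho=\ep/4$ and the rapid decay of $\hat g$.

For the second, choose $a\in\CcI((0,\infty))$ with $a(\sigma)=\sigma$ near $J$, and put $\varphi_s=e^{-isa(h|D|)/h}\varphi$. Then
\[
\varphi_s(y)=h^{-n/4}e^{i((y-x)\cdot\xi-s|\xi|)/h}\,g_s\big((y-x-s\omega)/\sqrt h\big),
\]
where
\[
\hat g_s(\eta)=\hat g(\eta)\exp\Big(-\frac{is}{h}\big[a(|\xi+\sqrt h\eta|)-|\xi|-\sqrt h\,\omega\cdot\eta\big]\Big).
\]
By Taylor's formula, $g_s$ stays in a bounded subset of the Schwartz space.

Let $\beta\in\CcI(B(0,1/4))$ equal one on $B(0,1/8)$, and set $\beta_s(y)=\beta((y-x-s\omega)/\ep)$. Then $\beta_0\varphi=\varphi$. Moreover, $(1-\beta_s)\varphi_s$ and its $s$-derivative are $O(h^\infty)$ in $L^2$. Since $\beta_s$ is supported in $\{d\ge\ep/4\}$, \eqref{eq:local} gives
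\[
\big(ih\pa_s-a(h\sqrt P)\big)(\beta_s\varphi_s)=O(h^\infty).
\]
We have $a(\sigma)=\sigma$ on $\supp\psi$, so Duhamel's formula yields
\[
U(t)\psi(h\sqrt P)\varphi=\psi(h\sqrt P)(\beta_t\varphi_t)+O(h^\infty).
\]
The claim now follows from \eqref{eq:cos} at time zero.
\end{proof}

We use this to cut the propagator at an intermediate time.

\begin{lemma}\label{lem:cut}
Fix $b>0$ and $\psi_1,\psi_2\in\CcI((0,\infty))$. Let $f_1,f_2$ be supported in $K_b$ and have norm at most one. For $t,t'\ge0$ put
\[
v=U(t)\psi_1(h\sqrt P)f_1,\qquad w=U(-t')\psi_2(h\sqrt P)f_2 .
\]
Then
\[
|\ang{v,w}|\le\norm v_{L^2(K_\gamma)}\norm w_{L^2(K_\gamma)}+O(h^\infty)
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $\gamma>b$ is independent of $h$;
\item[(ii)] $\gamma=\ep$ and $t,t'\ge1+4b$.
\end{enumerate}
\end{lemma}

\begin{proof}
We split the integral \eqref{eq:frame}. By \eqref{eq:frame2} and the Cauchy--Schwarz inequality, the region $d(x)\le\gamma-\sqrt h$ contributes at most $\norm v_{L^2(K_\gamma)}\norm w_{L^2(K_\gamma)}$.

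The region $|x|\ge C$ contributes $O(h^\infty)$ if $C$ is large, by \eqref{eq:cos} and \eqref{eq:frame2}. Since $v\in H^1_0(\Omega)$ and $\norm{h\nabla v}\le C$, integration by parts gives $\int|\xi|^2|\ang{v,\varphi_{x,\xi}}|^2d\mu\le C$. So for any $N$, the region $|\xi|\ge h^{-N}$ contributes $O(h^N)$.

What remains has $\mu$-measure bounded by a power of $h^{-1}$. It therefore suffices to show that, whenever $d(x)\ge\gamma-\sqrt h$, one of the pairings
\[
\ang{v,\varphi}=\ang{f_1,U(-t)\psi_1(h\sqrt P)\varphi},\qquad
\ang{w,\varphi}=\ang{f_2,U(t')\psi_2(h\sqrt P)\varphi}
\]
is uniformly $O(h^\infty)$. Note that $d(x)\ge\ep/2$. Choose $J$ as in Lemma~\ref{lem:packet} for both $\psi_1$ and $\psi_2$. If $|\xi|\notin J$, we are done.

Otherwise, by \S\ref{sec:convex}(a), $d$ is nondecreasing along the forward or the backward ray from $(x,\xi)$. The two cases are symmetric, so suppose it is the forward ray. By Lemma~\ref{lem:packet}, we need only check that $x+t'\omega$ lies at a distance from $K_b$ that is bounded below.

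In case (i), $d(x+t'\omega)\ge d(x)\ge\gamma-\sqrt h$, which suffices. In case (ii), suppose that $d(x+t'\omega)\le5b/4$. Then both $x$ and $x+t'\omega$ lie in $K_{5b/4}$, so $t'\le1+5b/2$. This contradicts $t'\ge1+4b$.
\end{proof}

\section{Weak non-trapping of singularities}

We now prove Theorem~\ref{thm:huygens}. We first obtain a single gain near $K$, then iterate it, and finally pass to an arbitrary cut-off. It is enough to treat positive times.

Let $M_b(t)$ be the norm of $\mathbf 1_{K_b}U(t)\psi(h\sqrt P)\mathbf 1_{K_b}$. Each bound on $M_b$ below is asserted for every $\psi$. If $\tilde\psi\in\CcI((0,\infty))$ equals one on $\supp\psi$, then
\begin{equation}\label{eq:split}
\ang{U(t+t')\psi(h\sqrt P)f_1,f_2}=\ang{U(t)\psi(h\sqrt P)f_1,\,U(-t')\tilde\psi(h\sqrt P)f_2},
\end{equation}
and Lemma~\ref{lem:cut} applies to the right side.

\emph{Step 1.} Let $\tau\ge2+9b$. For $t\in[1+4b,1+5b]$ we have $t'=\tau-t\ge1+4b$. Apply Lemma~\ref{lem:cut}(ii) to \eqref{eq:split} and average over $t$ in this interval. The Cauchy--Schwarz inequality and Lemma~\ref{lem:layer}, used for each of the two factors, give
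\begin{equation}\label{eq:onegain}
M_b(\tau)\le C\ep=Ch^{1/2-\delta}.
\end{equation}

\emph{Step 2.} Choose $\delta$ and $b_0>0$ so small that
\[
\frac{1/2-\delta}{\tau_0}\ge\kappa,\qquad \tau_0=2+9b_0 .
\]
For $b<b'<b_0$, Lemma~\ref{lem:cut}(i) gives
\[
M_b(t+t')\le M_{b'}(t)M_{b'}(t')+O(h^\infty),
\]
with $\tilde\psi$ in the second factor. By \eqref{eq:onegain} and induction on $N$,
\begin{equation}\label{eq:Ngain}
M_b(\tau)\le Ch^{N(1/2-\delta)}\quad\text{for all }b<b_0\text{ and }\tau\ge N\tau_0 .
\end{equation}

\emph{Step 3.} Fix $b<b_0$ and $B>b$ with $\supp\chi\subset B(0,B)\subset K_B$. Put $t_B=1+4B$ and let $\tau\ge3t_B$. Let $f_1,f_2$ be unit vectors supported in $K_B$. We use Lemma~\ref{lem:cut}(ii) twice, with $B$ in place of $b$, noting that $K_\ep\subset K_b$.

Taking $t=t_B$ in \eqref{eq:split} gives
\[
|\ang{U(\tau)\psi(h\sqrt P)f_1,f_2}|\le C\norm{U(t_B-\tau)\tilde\psi(h\sqrt P)f_2}_{L^2(K_b)}+O(h^\infty).
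\]
The last norm is the supremum of $|\ang{U(\tau-t_B)\tilde\psi(h\sqrt P)f_3,f_2}|$ over unit vectors $f_3$ supported in $K_b$. Cutting this pairing with $t'=t_B$ bounds it by $CM_b(\tau-2t_B)+O(h^\infty)$.

By \eqref{eq:Ngain}, we conclude that $M_B(\tau)\le Ch^{N(1/2-\delta)}$ whenever $\tau\ge3t_B+N\tau_0$. This proves the theorem with $T_0=3t_B+\tau_0$. \qed

\section{The exterior of a segment}

In this section we prove Proposition~\ref{prop:segment}, using Schwarzschild's classical method of alternating between the two tips \cite{S}. We need his formula for the half-plane. Let $\Im\lambda>0$, and let $u\in H^1(\{x_2>0\})$ solve $(\Lap-\lambda^2)u=0$ with $\pa_2u=0$ on $\{x_1>0,\ x_2=0\}$. Then
\begin{equation}\label{eq:schw}
u(x,0)=\frac1\pi\int_0^\infty\sqrt{\frac xs}\;\frac{e^{i\lambda(x+s)}}{x+s}\,u(-s,0)\,ds,\qquad x>0 .
\end{equation}
For imaginary $\lambda$ this is also the half-line Poisson kernel of $\sqrt{D^2-\lambda^2}$ computed in \cite{BMR}, and the general case follows from that one by analyticity.

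Let $K=[-1,0]\times\{0\}$. Let $q\in\CcI([2/5,3/5])$ satisfy $q(s)=q(1-s)$. Choose $\tilde q\in\CcI(\RR^2)$ with $\tilde q(-s,0)=q(s)$, and put
\[
u=\tilde q-R(\lambda)(\Lap-\lambda^2)\tilde q .
\]
For $\Im\lambda>0$ this is the decaying solution with boundary values $q$. By uniqueness it is symmetric in both axes of $K$. So \eqref{eq:schw} applies, and $u(-1-s,0)=u(s,0)$.

The function $\Phi(x)=x^{-1/2}e^{-i\lambda x}u(x,0)$ therefore satisfies $\Phi=\Phi_0+\mathcal K\Phi$, where
\begin{align*}
\Phi_0(x)&=\frac1\pi\int\frac{e^{i\lambda s}q(s)}{\sqrt s\,(x+s)}\,ds,\\
\mathcal K\Phi(x)&=\frac{e^{i\lambda}}\pi\int_0^\infty\sqrt{\frac s{1+s}}\;\frac{e^{2i\lambda s}\,\Phi(s)}{x+1+s}\,ds .
\end{align*}
By \eqref{eq:schw}, $\Phi$ belongs to the Banach space $\mathcal B$ of bounded holomorphic functions on $\Re x>-1/4$. For $\Re\lambda>0$ we may rotate the last contour to $\arg s=\pi/4$. This continues $\mathcal K:\mathcal B\to\mathcal B$ holomorphically to the region
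\[
\Re\lambda\gg1,\qquad -2\log\Re\lambda<\Im\lambda<1 .
\]
Expanding the integrand at $s=0$, we find in this region
\[
\mathcal K=z\big(\Pi+O(|\lambda|^{-1})\big),\qquad z=c\,e^{i\lambda}\lambda^{-3/2},\qquad \Pi\Phi(x)=\frac{\Phi(0)}{1+x},
\]
with $c=\pi^{-1}\Gamma(3/2)(i/2)^{3/2}$.

The operator $\Pi$ is a projection of rank one, and $|z|\le C|\lambda|^{1/2}$. Hence $z^{-1}\mathcal K$ has a simple eigenvalue $\alpha(\lambda)=1+O(|\lambda|^{-1})$ with spectral projection $\Pi_\lambda=\Pi+O(|\lambda|^{-1})$. On the complementary subspace $\norm{\mathcal K}=O(|\lambda|^{-1/2})$. It follows that
\[
\Phi=\frac{\Pi_\lambda\Phi_0}{1-z\alpha}+\text{a holomorphic function of }\lambda .
\]
Taking logarithms and applying Rouch\'e's theorem, we see that $z\alpha=1$ has a solution $\lambda_k=2\pi k-\frac{3i}2\log k+O(1)$ for each large $k$.

Given $k$, take
\[
q(s)=\theta(s)\big(e^{-i\lambda_ks}+e^{-i\lambda_k(1-s)}\big),
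\]
where $\theta\ge0$ is a fixed nonzero function in $\CcI([2/5,3/5])$, symmetric about $1/2$. At $\lambda=\lambda_k$ the second exponential contributes $O(k^{-\infty})$ to $\Phi_0$. So $\norm{\Phi_0}_{\mathcal B}\le C$ and $|\Phi_0(0)|\ge1/C$, and hence $\Pi_{\lambda_k}\Phi_0\ne0$. Thus $\Phi$ has a pole at $\lambda_k$. Its leading coefficient is a nonzero holomorphic function of $x$, so it does not vanish identically on $1<x<2$. Therefore $u$ has a pole at $\lambda_k$, and so does the continued resolvent. \qed

\section{From weak non-trapping to the resolvent estimate}

We now follow Vainberg's argument \cite{V}, which is adapted to finite smoothing in \cite{BW} and made quantitative in \cite{G}; see also \cite[\S4.6]{DZ}. We give the details because we need uniformity in $K$. For functions of time we write $\hat v(\lambda)=\int e^{i\lambda t}v(t)\,dt$.

\subsection{Preliminaries}

Write $B_\rho=B(0,\rho)$, and choose $\rho\ge4$ with $\supp\chi\subset B_\rho$. Fix $\kappa<\kappa'<1/4$. Let $T_0$ be given by Theorem~\ref{thm:huygens} for $\kappa'$ and a cut-off equal to one on $B_{\rho+1}$. Put $\ell=2\rho+6$, and let $T>T_0$ be a large constant to be chosen below.

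The estimate in Theorem~\ref{thm:res} follows from the spectral theorem when $\Im\lambda\ge1$. So we assume
\[
h=(\Re\lambda)^{-1},\qquad \nu=|\Im\lambda|\le\kappa\log(1/h).
\]
For $f\in L^2(\Omega\cap B_\rho)$ let
\[
w(t)=\mathbf 1_{t\ge0}\,\frac{\sin t\sqrt P}{\sqrt P}f .
\]

\begin{lemma}\label{lem:ft}
For $\vartheta$ in a bounded subset of $\CcI([T,T+\ell])$,
\[
\norm{\widehat{\vartheta\,\pa_tw}(\lambda)}_{L^2(B_\rho)}+\norm{\widehat{\vartheta w}(\lambda)}_{H^1(B_\rho)}
\le Ch^{\kappa'(T-T_0)}e^{(T+\ell)\nu}\norm f .
\]
\end{lemma}

\begin{proof}
Choose $\psi\in\CcI((0,\infty))$ equal to one on $[1/2,2]$, and split $f$ using $\psi(h\sqrt P)$.

For the part $\psi(h\sqrt P)f$, apply Theorem~\ref{thm:huygens} to $\psi(\sigma)$ and to $\sigma^{\pm1}\psi(\sigma)$. The gradient is handled by the inequality
\begin{equation}\label{eq:cacc}
\norm{\nabla u}_{L^2(B_\rho)}^2\le C\big(\norm{Pu}_{L^2(B_{\rho+1})}+\norm u_{L^2(B_{\rho+1})}\big)\norm u_{L^2(B_{\rho+1})},
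\end{equation}
which follows by integration by parts for $u$ locally in the domain of $P$.

On the remaining part, the two expressions are spectral multipliers in $\sigma=\sqrt P$, supported where $|\lambda\pm\sigma|\ge c(h^{-1}+\sigma)$. Integration by parts in $t$ bounds them by $C_Nh^N(1+\sigma)^{-N}e^{(T+\ell)\nu}$ for every $N$.
\end{proof}

\subsection{The resolvent estimate}

\begin{proof}[Proof of Theorem~\ref{theorem:placeholder}]
\renewcommand{\qedsymbol}{}
\end{proof}
\vspace{-2\baselineskip}

Choose $\chi_0\in\CcI(B_2)$ equal to one near $\overline{B_1}$, and $\chi_1\in\CcI(B_3)$ equal to one near $\overline{B_2}$. Let $\zeta(t)$ be smooth, equal to one for $t\le T$ and to zero for $t\ge T+1$. Then
\[
(P-\lambda^2)\widehat{\zeta w}=f+e,\qquad e=\int e^{i\lambda t}(\zeta''w+2\zeta'\pa_tw)\,dt .
\]
Let $E_+$ be the forward fundamental solution of the free wave equation and $R_0(\lambda)$ the free resolvent. Set
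\[
V=E_+*\big((1-\chi_1)f\,\delta_{t=0}-[\Lap,\chi_1]\zeta w\big),
\]
so that
\[
\hat V=R_0(\lambda)\big((1-\chi_1)f-[\Lap,\chi_1]\widehat{\zeta w}\big).
\]
Define
\[
Q(\lambda)f=\chi_1\widehat{\zeta w}+(1-\chi_0)\hat V,\qquad
F(\lambda)f=\chi_1e-[\Lap,\chi_0]\hat V .
\]
Both $\chi Q$ and $F$ are holomorphic for $\Re\lambda>0$, and $F$ acts on $L^2(\Omega\cap B_\rho)$. For $\Im\lambda>0$, direct computation gives $(P-\lambda^2)Qf=f+Ff$. Hence
\begin{equation}\label{eq:param}
Q(\lambda)=R(\lambda)\big(I+F(\lambda)\big).
\end{equation}

We claim that
\begin{equation}\label{eq:F}
\norm{F(\lambda)}\le Ch^{\kappa'(T-T_0)}e^{(T+2\ell)\nu}.
\end{equation}
Lemma~\ref{lem:ft} gives this bound for $\chi_1e$, so it remains to estimate $\hat V$ in $H^1(B_2)$. The function $(1-\chi_1)w$ is the free forward solution with source $(1-\chi_1)f\delta_{t=0}-[\Lap,\chi_1]w$, and it vanishes on $B_2$. Therefore
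\begin{equation}\label{eq:V}
V=E_+*\big([\Lap,\chi_1](1-\zeta)w\big)\quad\text{on }\RR\times B_2 .
\end{equation}
Take $\vartheta_0\in\CcI((0,1))$ of integral one, and put $\vartheta_\lambda(t)=e^{-i\lambda t}\vartheta_0(t)$. Convolution in time with $\vartheta_\lambda$ does not change the Fourier transform at $\lambda$. With $\zeta_1(t)=\zeta(t-2\rho-3)$, we thus have for $\Im\lambda>0$
\begin{equation}\label{eq:twoterms}
\hat V(\lambda)=\int e^{i\lambda t}\zeta_1(t)(\vartheta_\lambda*V)(t)\,dt+\int e^{i\lambda s}\Theta(s)V(s)\,ds,
\end{equation}
where $\Theta(s)=\int(1-\zeta_1(t))\vartheta_0(t-s)\,dt$.

The first integral is entire in $\lambda$, and on $B_2$ it runs over $T\le t\le T+2\rho+4$. By \eqref{eq:V}, $\vartheta_\lambda*V$ agrees there with the free forward solution whose source is
\[
e^{-i\lambda t}\,[\Lap,\chi_1]\int e^{i\lambda s}\vartheta_0(t-s)(1-\zeta(s))w(s)\,ds .
\]
Lemma~\ref{lem:ft} bounds this source in $L^2$. The free energy estimate on a time interval of length at most $\ell$ then bounds the first integral as in \eqref{eq:F}.

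In the second integral, $\Theta=0$ for $s\le T+2\rho+2$ and $\Theta=1$ for $s\ge T+2\rho+4$. The source defining $V$ is supported in $[0,T+1]\times B_\rho$. If $n=3$, the integral therefore vanishes on $B_2$ by the strong Huygens principle. If $n=2$, only the part $(2\pi)^{-1}(t^2-|x|^2)^{-1/2}$, $t\ge|x|+1$, of $E_+$ contributes. So $V$ extends holomorphically to $\Re s>T+2\rho+2$, with all $s$-derivatives $O(\norm f)$ in $H^1(B_2)$. Turn the part $s\ge T+2\rho+4$ of the contour vertically upward, and integrate by parts. This continues the integral to $\Re\lambda>0$ and shows that it is $O(h^\infty)\norm f$. The claim \eqref{eq:F} follows.

Now fix $T$ so large that $\kappa'(T-T_0)>\kappa(T+2\ell)$. By \eqref{eq:F}, $\norm{F(\lambda)}\le1/2$ for small $h$. So \eqref{eq:param} provides the holomorphic continuation
\[
\chi R(\lambda)\chi=\chi Q(\lambda)(I+F(\lambda))^{-1}\chi .
\]
Finally, the energy estimate and one integration by parts in $t$ give
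\[
h^{-1}\norm{\widehat{\zeta w}}+\norm{\nabla\widehat{\zeta w}}\le Ce^{(T+1)\nu}\norm f .
\]
The cut-off free resolvent is $O(he^{C\nu})$ in the region considered. Hence $\norm{\chi Q(\lambda)}\le Che^{C\nu}$. This proves Theorem~\ref{thm:res}, after enlarging $T$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
The resonances form a discrete set, symmetric under $\lambda\mapsto-\bar\lambda$, so Theorem~\ref{thm:res} gives the first statement.

For the expansion we deform a contour, as in \cite{TZ}. For $f\in\CcI(\Omega)$,
\[
\chi\frac{\sin t\sqrt P}{\sqrt P}\chi f=\frac1{2\pi}\int_{\Im\lambda=1}e^{-i\lambda t}\chi R(\lambda)\chi f\,d\lambda .
\]
For large $\Lambda$, move the contour to
\[
\Im\lambda=-A-\tfrac\kappa2\log_+\big(|\Re\lambda|/\Lambda\big).
\]
This is justified by Theorem~\ref{thm:res} and the identity $\lambda^2R(\lambda)\chi f=R(\lambda)P\chi f-\chi f$, and it crosses exactly the poles with $\Im\lambda_j>-A$. On the new contour, Theorem~\ref{thm:res} and \eqref{eq:cacc} bound the integrand in $H^1$ by $Ce^{-(t-T)|\Im\lambda|}\norm f$. For $t\ge T+4/\kappa$ its integral is at most $Ce^{-At}\norm f$. General $f$ follow by density.
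\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:nonfocus}}\label{sec:multiplier}

Translate so that $x_0=0$. Suppose first that $K$ is smooth and that $0$ is an interior point. In polar coordinates, $\Omega=\{r>\varrho(\omega)\}$ with $\varrho$ smooth and positive. Let $G\in\CcI((-\infty,0)\times\Omega)$ be real, and let $u$ be the forward solution of $(\pa_t^2+P)u=G$. We will show that
\begin{equation}\label{eq:morawetz}
\int_\Omega(t-r)_+^2\,|\pa_tu(t)|^2\,dx\le\iint r^3G^2\,dx\,ds,\qquad t>0 .
\end{equation}

Put $\phi=ru$, $L=\pa_t+\pa_r$ and $\Lb=\pa_t-\pa_r$. With $\nabla_\omega$ the gradient on the unit sphere, the equation reads
\[
L\Lb\phi-r^{-2}\operatorname{div}_\omega\nabla_\omega\phi=rG .
\]
We multiply it by $aL\phi+b\Lb\phi$, where
\[
a=\big(r+\max(t,r)\big)^2,\qquad b=(t-r)_+^2 .
\]
In $t>r$ this is Morawetz's conformal multiplier \cite{M}. In $t<r$ it is the multiplier $4r^2L$ of Dafermos and Rodnianski \cite{DR}. The coefficients are locally Lipschitz, so no term arises on $t=r$. We obtain
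\[
(aL\phi+b\Lb\phi)\,rG=\pa_t\mathsf e+\pa_rj_r+\operatorname{div}_\omega j_\omega+\mathsf q,
\]
where
\begin{align*}
2\mathsf e&=a(L\phi)^2+b(\Lb\phi)^2+(a+b)r^{-2}|\nabla_\omega\phi|^2,\\
2j_r&=-a(L\phi)^2+b(\Lb\phi)^2+(a-b)r^{-2}|\nabla_\omega\phi|^2,\\
j_\omega&=-r^{-2}(aL\phi+b\Lb\phi)\nabla_\omega\phi,\\
2\mathsf q&=-(\Lb a)(L\phi)^2-(Lb)(\Lb\phi)^2-\big(L(ar^{-2})+\Lb(br^{-2})\big)|\nabla_\omega\phi|^2 .
\end{align*}
Substituting the values of $a$ and $b$, we find $\mathsf q=0$ for $t>r$, and $\mathsf q=4r(L\phi)^2$ for $t<r$.

Integrate over $\Omega$ with respect to $dr\,d\omega$. On the boundary $\pa_t\phi=0$ and $\nabla_\omega\phi=-(\pa_r\phi)\nabla_\omega\varrho$. The flux terms therefore give
\[
\int_{S^2}\big(-j_r+j_\omega\cdot\nabla_\omega\varrho\big)\,d\omega
=\frac12\int_{S^2}(a-b)(\pa_r\phi)^2\big(1+\varrho^{-2}|\nabla_\omega\varrho|^2\big)\,d\omega\ \ge\ 0 .
\]
Let $W(t)=\int\mathsf e\,dr\,d\omega$. For $t>0$ we have $G=0$, so $W'\le0$. For $t<0$,
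\[
W'\le\int\big(4r^3|G|\,|L\phi|-4r(L\phi)^2\big)\,dr\,d\omega\le\int r^5G^2\,dr\,d\omega=\int r^3G^2\,dx .
\]
Since $a\ge b$, we have $\mathsf e\ge b(\pa_t\phi)^2$. This proves \eqref{eq:morawetz}.

Next we dualize. For $T>0$ we have $\pa_tu(T)=\int\cos((T-s)\sqrt P)G(s)\,ds$. So for $f\in\CcI(\Omega\cap\{r<T\})$, \eqref{eq:morawetz} gives
\[
\Big|\int_{-\infty}^0\ang{\cos((T-s)\sqrt P)f,G(s)}\,ds\Big|
\le\norm{(T-r)^{-1}f}\,\norm{r^{3/2}G}_{L^2_{s,x}} .
\]
Taking the supremum over $G$ proves the proposition in the smooth case.

For general $K$, choose smooth convex bodies $K^j$ that decrease to $K$ and contain $K$ in their interiors. Suitable sublevel sets of mollifications of $d$ will do. Let $P_j$ be the corresponding Dirichlet Laplacians. The spaces $H^1_0(\RR^3\setminus K^j)$ increase, and their union is dense in $H^1_0(\Omega)$. By monotone convergence of quadratic forms, the resolvents of $P_j$, extended by zero, converge strongly to that of $P$. Hence $\cos(t\sqrt{P_j})f\to\cos(t\sqrt P)f$ in $L^2$ for each $t$ and each $f\in\CcI(\Omega)$. The inequality for $P_j$ has constant one, so it passes to the limit by Fatou's lemma. It extends to general $f$ by density. \qed

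\end{document}
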